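\documentclass[12pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Nonuniform hyperbolicity from smooth admissibility and H\"older structural stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ergodic measures of positive entropy for diffeomorphisms of closed manifolds of any dimension. Such a measure is shown to be hyperbolic if and only if, for every $C^\infty$ vector field, Mather's equation has a solution that is H\"older continuous on a set of positive measure. Our main result is a nonlinear counterpart, and a step towards the $C^r$ stability conjecture for $2\le r\le\infty$: if a diffeomorphism is bi-H\"older conjugate to all its $C^r$-small perturbations, then every Lyapunov exponent of every ergodic measure is, in absolute value, at least a fixed positive multiple of the entropy. As a further application, cohomology-free diffeomorphisms have zero topological entropy.
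\end{abstract}

\section{Introduction}
Hyperbolicity can be recognized from the way in which a dynamical system responds to perturbations. Let $f$ be a diffeomorphism of a closed manifold $M$. Suppose that a family $f_t$ with $f_0=f$ satisfies $\phi_t\circ f=f_t\circ\phi_t$, where $\phi_0$ is the identity. Formal differentiation at $t=0$ leads to the equation
\begin{equation}\label{adm}
v(x)-A(f^{-1}x)\,v(f^{-1}x)=w(x),
\end{equation}
with $A=Df$. The \emph{input} $w$ describes the perturbation and the \emph{output} $v$ describes the conjugacy. Mather~\cite{Mather} showed that $f$ is Anosov exactly when each continuous input has a unique continuous output. By Ma\~n\'e~\cite{ManeAS}, solvability without uniqueness characterizes Axiom~A with strong transversality.

The nonlinear form of this principle is the stability conjecture of Palis and Smale~\cite{PS}: a diffeomorphism that is topologically conjugate to all its $C^r$-small perturbations should satisfy Axiom~A. Ma\~n\'e~\cite{Mane} proved it for $r=1$. His proof depends on the closing lemma and on Franks' lemma, which are $C^1$ tools, and to our knowledge the conjecture is open for every $r\ge2$. We refer to~\cite{Pujals} for a discussion and to~\cite{CM} for the solution of a related problem for geodesic flows of surfaces. Hyperbolicity also follows from Lipschitz or sufficiently good H\"older shadowing~\cite{PT,Tikhomirov}. There, however, the errors are chosen freely at each time and need not come from a smooth perturbation of $f$.

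A cocycle is \emph{nonuniformly hyperbolic} with respect to an ergodic measure if it has no zero Lyapunov exponent. Chemnitz and Dragi\v cevi\'c~\cite{CD} found a version of Mather's theorem for this notion. For a compact log-integrable cocycle over an aperiodic base, they proved that nonuniform hyperbolicity is equivalent to the unique solvability of~\eqref{adm} in a pair of weighted $L^\infty$ spaces. To exclude a zero exponent, they construct inputs on Rokhlin towers. These inputs are merely measurable, so they do not correspond to perturbations of a diffeomorphism.

Our aim is to detect zero exponents with $C^\infty$ inputs and $C^\infty$ perturbations. This turns out to be possible whenever the entropy is positive. We call $f\in\Diff^r(M)$ \emph{$C^r$ H\"older stable} if every $g$ in a $C^r$ neighbourhood of $f$ is conjugate to $f$ by a homeomorphism $\phi$ such that $\phi$ and $\phi^{-1}$ are H\"older continuous. The H\"older exponents and constants may depend on $g$, and $\phi$ need not be close to the identity. Anosov diffeomorphisms have this property~\cite[Chapters 18 and 19]{KH}. We write $\chi(f,\mu)$ for the smallest absolute value of a Lyapunov exponent of an ergodic measure $\mu$.

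\begin{theorem}\label{thm:stability}
Let $2\le r\le\infty$ and let $f\in\Diff^r(M)$ be $C^r$ H\"older stable. There is $c>0$ such that
\[
\chi(f,\mu)\ge c\,h_\mu(f)\qquad\text{for every ergodic measure $\mu$.}
\]
In particular, every ergodic measure of positive entropy is hyperbolic.
\end{theorem}

No domination, partial hyperbolicity or existence of periodic points is assumed. Periodic points come out as a consequence: by Katok's theorem~\cite{Katok} and the variational principle, their upper exponential growth rate is at least $h_{\rm top}(f)$ whenever the latter is positive. Theorem~\ref{thm:stability} does not settle the stability conjecture, since it requires H\"older conjugacies and says nothing about measures of zero entropy.

We deduce Theorem~\ref{thm:stability} from a result of Kupka--Smale type, in which periodic orbits are replaced by measures. By a \emph{model} $(Y,T,\nu,b)$ we mean a compact metric space $Y$, a homeomorphism $T$ of $Y$, an ergodic measure $\nu$, and a number $b>0$ such that $Y$ can be covered by $O(\delta^{-b})$ sets of diameter at most $\delta$ as $\delta\to0$.

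\begin{theorem}\label{thm:KS}
Every nonempty open subset of $\Diff^\infty(M)$ carries a compactly supported probability measure with the following property. Given a model $(Y,T,\nu,b)$, for almost every $g$ and every continuous $\phi\colon Y\to M$ that satisfies $\phi\circ T=g\circ\phi$ and is $\alpha$-H\"older on a set of positive $\nu$-measure, the measure $\mu=\phi_*\nu$ satisfies
\[
\chi(g,\mu)\ge\frac{\alpha}{80\,b}\,h_\mu(g).
\]
\end{theorem}

The linear version of the argument characterizes nonuniform hyperbolicity. It applies in particular to $A=Df$ when $f$ is $C^2$.

\begin{theorem}\label{thm:Mather}
Let $A$ be a H\"older cocycle over a $C^1$ diffeomorphism $f$, and let $\mu$ be an ergodic measure with $h_\mu(f)>0$. The following are equivalent, where~\eqref{adm} is required to hold $\mu$-a.e.:
\begin{enumerate}[(i)]
\item $A$ is nonuniformly hyperbolic with respect to $\mu$;
\item for every H\"older section $w$, equation~\eqref{adm} has a unique measurable solution, and this solution is H\"older on sets of measure arbitrarily close to $1$;
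\item for every $C^\infty$ section $w$, equation~\eqref{adm} has a measurable solution that is H\"older on some set of positive measure.
\end{enumerate}
\end{theorem}

The implication $(i)\Rightarrow(ii)$ is Proposition~\ref{prop:direct}, $(ii)\Rightarrow(iii)$ is trivial, and $(iii)\Rightarrow(i)$ is contained in Theorem~\ref{thm:converse}. Neither the positivity of the entropy nor the H\"older condition in $(iii)$ can be dropped; see Remarks~\ref{rem:entropy} and~\ref{rem:bounded}.

A $C^\infty$ diffeomorphism is \emph{cohomology-free} if every smooth function has the form $u\circ f-u+\text{const}$ with $u$ smooth. Katok conjectured that the only examples, up to smooth conjugacy, are Diophantine translations of tori. This is known in low dimensions and for homogeneous systems; see~\cite{Forni,FFRH}. We obtain the following conclusion in all dimensions.

\begin{corollary}\label{cor:CF}
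Let $f\in\Diff^1(M)$. If the smooth functions of the form $u\circ f-u$ with $u$ H\"older form a subspace of finite codimension in $C^\infty(M)$, then $h_{\rm top}(f)=0$. In particular, cohomology-free diffeomorphisms have zero topological entropy.
\end{corollary}

These results rest on Lemma~\ref{lem:markers}, which replaces the closing lemma. Positive entropy provides any prescribed number of orbit segments of length $N$ that begin exponentially close together and end exponentially close together, while each of them passes through a point that is isolated at a subexponential scale. Smooth perturbations near these points move the segments independently. In a direction with a small exponent the displacement does not die out, so the endpoints can no longer all match.

The paper is organized as follows. Section~\ref{sec:prelim} collects known tools and introduces a random smooth perturbation. Sections~\ref{sec:direct} and~\ref{sec:converse} treat the two directions of Theorem~\ref{thm:Mather}. Theorems~\ref{thm:stability} and~\ref{thm:KS} are proved in Section~\ref{sec:stability}.

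\section{Preliminaries}\label{sec:prelim}
Let $M$ be a closed smooth manifold of dimension $d\ge1$, embedded in $\R^D$ and equipped with the Euclidean distance. For a diffeomorphism $g$ we set $d^g_n(x,y)=\max_{0\le j\le n}|g^jx-g^jy|$ and denote the closed balls of this metric by $B^g_n(x,\delta)$. The letter $C$ stands for constants that may change from line to line and never depend on $N$.

Let $\cE$ be a smooth vector bundle over $M$. After increasing $D$, we regard it as a subbundle of $M\times\R^D$, with orthogonal projections $\pi_x\colon\R^D\to\cE_x$. Sections are then maps into $\R^D$. A \emph{H\"older cocycle} over $f$ is a family of isomorphisms $A(x)\colon\cE_x\to\cE_{fx}$ such that $x\mapsto A(x)\pi_x$ is H\"older continuous. Its iterates are denoted by $\cA(x,n)\colon\cE_x\to\cE_{f^nx}$, $n\in\mathbb Z$.

Fix an ergodic measure $\mu$ and let $\chi\ge0$ be the smallest absolute value of a Lyapunov exponent of $A$. Let $P(x)$ project onto the sum of the Oseledets spaces with negative exponents along the remaining ones, and let $Q(x)=\Id-P(x)$. We use the multiplicative ergodic theorem in the following form~\cite[Section 4.3]{Arnold}.

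\begin{theorem}\label{MET}
For every $\eps>0$ there is a measurable function $R\ge1$ such that, on an invariant set of full measure and for all $n\ge0$,
\[
R(f^{\pm n}x)\le e^{\eps n}R(x),\qquad
\|\cA(x,n)P(x)\|+\|\cA(x,-n)Q(x)\|\le R(x)e^{(\eps-\chi)n}.
\]
\end{theorem}

Write $x_n=f^nx$. The \emph{defects} of a sequence $u_n\in\cE_{x_n}$ are the vectors $e_n=u_n-A(x_{n-1})u_{n-1}$. For $l\le n\le m$ we have the variation of constants formula
\begin{equation}\label{voc}
\begin{split}
u_n={}&\cA(x_l,n-l)P(x_l)u_l+\sum_{l<j\le n}\cA(x_j,n-j)P(x_j)e_j\\
&+\cA(x_m,n-m)Q(x_m)u_m-\sum_{n<j\le m}\cA(x_j,n-j)Q(x_j)e_j.
\end{split}
\end{equation}
An \emph{adjoint solution} is a sequence $\eta_n\in\cE_{x_n}$ with $\eta_{n-1}=A(x_{n-1})^*\eta_n$. It satisfies
\begin{equation}\label{pairing}
\langle\eta_N,u_N\rangle-\langle\eta_0,u_0\rangle=\sum_{n=1}^N\langle\eta_n,e_n\rangle.
\end{equation}

\begin{lemma}\label{lem:finite}
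For $\mu$-a.e.\ $x$ there is an adjoint solution $\eta_n(x)$, measurable in $x$, such that the following holds. If $\kappa>\chi$ and $\eps>0$, then for all sufficiently large $N$,
\begin{equation}\label{neutral}
e^{-\kappa N}\le|\eta_n|\le e^{\kappa N},\qquad 0\le n\le N,
\end{equation}
and every sequence $u_n\in\cE_{x_n}$ satisfies
\begin{equation}\label{apriori}
\max_{0\le n\le N}|u_n|\le e^{\eps N}\Big(|u_0|+|u_N|+\sum_{n=1}^N|e_n|\Big).
\end{equation}
\end{lemma}
\begin{proof}
The exponents of the cocycle $(A^*)^{-1}$ are the negatives of those of $A$. Let $\eta_0(x)$ be a measurable unit section of one of its Oseledets spaces with exponent $\pm\chi$, and let $\eta_n(x)$ be its iterates. Then $\frac1n\log|\eta_n|\to\pm\chi$, which gives~\eqref{neutral}. By Theorem~\ref{MET} with $\eps/3$, all operators in~\eqref{voc} with $l=0$ and $m=N$ have norm at most $R(x)e^{2\eps N/3}$. This gives~\eqref{apriori}.
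\end{proof}

We need two facts about entropy. The first is the theorem of Brin and Katok~\cite{BK}. One radius serves almost all points, because the lower local entropy at a fixed radius is monotone along orbits and hence a.e.\ constant. The second is due to Ornstein and Weiss~\cite{OW}; see also~\cite[Section II.5]{Shields}.

\begin{theorem}\label{thm:entropy}
Let $\mu$ be an ergodic measure of $g\in\Diff^1(M)$.
\begin{enumerate}[(i)]
\item If $0<h_0<h_\mu(g)$, there is $\delta>0$ such that $\mu\{x:\mu(B^g_N(x,\delta))\le e^{-h_0N}\}\to1$.
\item Let $\mathcal P$ be a finite partition and $\mathcal P_\ell=\bigvee_{j=0}^{\ell-1}g^{-j}\mathcal P$. Then, for $\mu$-a.e.\ $x$,
\[
\lim_{\ell\to\infty}\frac1\ell\log\min\{n\ge1:g^nx\in\mathcal P_\ell(x)\}=h_\mu(g,\mathcal P).
\]
\end{enumerate}
\end{theorem}

Next is Yomdin's reparametrization of Bowen balls~\cite{Yomdin,Gromov,Buzzi}. Its constants depend on $g$ only through bounds for finitely many derivatives.

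\begin{theorem}\label{thm:Yomdin}
Let $\mathcal K\subset\Diff^\infty(M)$ be compact and let $\gamma>0$. There are $\delta,C>0$ such that, for all $g\in\mathcal K$, $x\in M$ and $n\ge0$, the ball $B^g_n(x,3\delta)$ is covered by the images of at most $Ce^{\gamma n}$ maps $\psi\colon[0,1]^d\to M$ of class $C^1$ with $\|D(g^j\circ\psi)\|\le1$ for $0\le j\le n$.
\end{theorem}

Subdividing $[0,1]^d$, we see that for $0<\sigma\le1$ this ball is covered by at most $Ce^{\gamma n}\sigma^{-d}$ closed sets of $d^g_n$-diameter at most $\sigma/2$.

We also use the stable manifold theorem of Pesin and Ruelle~\cite{Ruelle}.

\begin{theorem}\label{thm:stable}
Let $\mu$ be an ergodic measure of $g\in\Diff^2(M)$, and let $\lambda>0$ be such that $-\lambda$ is not a Lyapunov exponent. For $\mu$-a.e.\ $x$, the set
\[
W^\lambda_g(x)=\Big\{y\in M:\limsup_{n\to\infty}\tfrac1n\log|g^nx-g^ny|\le-\lambda\Big\}
\]
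is an injectively immersed Euclidean space. Its dimension is the number of exponents smaller than $-\lambda$, counted with multiplicity.
\end{theorem}

Finally, we introduce the random perturbation. It involves three subexponential scales,
\[
r_N=e^{-N^{1/2}},\qquad\rho_N=e^{-N^{2/3}},\qquad t_N=e^{-N^{3/4}}.
\]
Let $Z_N$ be a maximal $\rho_N$-separated subset of $M$. Fix a smooth function $\theta\colon\R^D\to[0,1]$ with $\theta(x)=1$ for $|x|\le2$ and $\theta(x)=0$ for $|x|\ge3$, and put $\theta_{N,z}(x)=\theta((x-z)/\rho_N)$. For large $N$,
\begin{equation}\label{bump}
|x-z|\le2\rho_N\quad\Longrightarrow\quad\theta_{N,z}(x)=1,\ \text{ and }\ \theta_{N,z}(x')=0\ \text{ whenever }|x'-x|\ge r_N.
\end{equation}
Let $\Omega$ be the compact space of families $\omega=(\omega_{N,z})_{N\ge1,\,z\in Z_N}$ with $\omega_{N,z}\in[-1,1]^D$, and let $\PP$ be the product of the uniform distributions. Define
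\[
\xi_\omega=\sum_{N\ge1}t_N\sum_{z\in Z_N}\theta_{N,z}\,\omega_{N,z}.
\]
For each $N$, at most $7^D$ of the functions $\theta_{N,z}$ are nonzero at any given point. Moreover, $\sum_Nt_N\rho_N^{-j}<\infty$ for every $j$. Hence $\omega\mapsto\xi_\omega$ is a continuous map from $\Omega$ to $C^\infty(M,\R^D)$.

\section{Nonuniform hyperbolicity implies admissibility}\label{sec:direct}
This direction is standard and does not use entropy. The solution is given by the same series as in~\cite[Section 3]{CD}, and we only have to examine its regularity.

\begin{proposition}\label{prop:direct}
If $\chi>0$, then statement $(ii)$ of Theorem~\ref{thm:Mather} holds.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{MET} with $\eps=\chi/5$. For $n\ge0$, the operators $\cA(x_{-n},n)P(x_{-n})$ and $\cA(x_n,-n)Q(x_n)$ have norm at most $R(x)e^{-3\eps n}$. Thus
\[
v(x)=\sum_{n\ge0}\cA(x_{-n},n)P(x_{-n})w(x_{-n})-\sum_{n\ge1}\cA(x_n,-n)Q(x_n)w(x_n)
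\]
converges, solves~\eqref{adm}, and satisfies $|v|\le CR$. If $u$ is a measurable solution with zero input, then by recurrence $|u(x_n)|$ is bounded along sequences tending to $+\infty$ and to $-\infty$. Formula~\eqref{voc} gives $u(x)=0$ a.e., which proves uniqueness.

Let $L$ be a Lipschitz constant for $f^{\pm1}$. Choose $\alpha\in(0,1]$ so small that $L^\alpha\le e^\eps$ and that $A$ and $w$ are $\alpha$-H\"older. Take $x,y$ in the invariant set of Theorem~\ref{MET} with $R(x),R(y)\le R_0$, and put $u_n=v(x_n)-\pi_{x_n}v(y_n)$. Then $|u_n|\le Ce^{\eps|n|}$, and the defects are
\[
e_n=\pi_{x_n}\big(w(x_n)-w(y_n)\big)+\pi_{x_n}\big(A(x_{n-1})\pi_{x_{n-1}}-A(y_{n-1})\pi_{y_{n-1}}\big)v(y_{n-1}).
\]
Hence $|e_n|\le Ce^{2\eps|n|}|x-y|^\alpha$. Letting $l\to-\infty$ and $m\to\infty$ in~\eqref{voc}, we obtain $|u_0|\le C|x-y|^\alpha$. Since $v(x)-v(y)=u_0+(\pi_x-\pi_y)v(y)$, the section $v$ is $\alpha$-H\"older on a set whose measure tends to $1$ as $R_0\to\infty$.
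\end{proof}

\section{From smooth admissibility to nonuniform hyperbolicity}\label{sec:converse}
We prove the converse in a form that allows finitely many obstructions.

\begin{theorem}\label{thm:converse}
In the setting of Theorem~\ref{thm:Mather}, suppose that $A$ has a zero Lyapunov exponent. For every finite-dimensional space $W$ of smooth sections there is a smooth section $w$ such that no input in $w+W$ has a measurable output that is H\"older on a set of positive measure.
\end{theorem}

The proof requires two auxiliary results, which are used again in Section~\ref{sec:stability}. In both, $\mu$ is an ergodic measure of $g\in\Diff^1(M)$ with $h_\mu(g)>0$. We fix a Lipschitz constant $L\ge2$ for $g^{\pm1}$ and put $\ell=\lfloor\sqrt N/(2\log L)\rfloor$, so that $L^\ell r_N\le e^{-\sqrt N/2}$. The first result is a familiar consequence of the Ornstein--Weiss theorem; compare~\cite{BS}.

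\begin{lemma}\label{lem:recurrence}
Let $S_N$ be the set of points $x$ such that $|g^nx-x|<r_N$ for some $n$ with $0<|n|\le N$. Then $\mu(S_N)\to0$.
\end{lemma}
\begin{proof}
Cover $M$ by finitely many small balls $B(z,\varrho)$, choosing each radius at a point of differentiability of the monotone function $\varrho\mapsto\mu(B(z,\varrho))$. The $t$-neighbourhood of their bounding spheres then has measure at most $Ct$. If the balls are small enough, the partition $\mathcal P$ that they generate satisfies $h_\mu(g,\mathcal P)>0$.

If $B(x,r_N)\not\subset\mathcal P_\ell(x)$, then some $g^jx$ with $0\le j<\ell$ lies within $L^\ell r_N$ of one of the spheres. Such points $x$ form a set of measure at most $C\ell e^{-\sqrt N/2}$, which tends to $0$. Since $\ell^{-1}\log N\to0$, Theorem~\ref{thm:entropy}$(ii)$ shows that the measure of the set of points $x$ returning to $\mathcal P_\ell(x)$ within time $N$ also tends to $0$. This deals with $n>0$. For $n<0$, apply the same argument to $g^{-1}$.
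\end{proof}

Let $(Y,T,\nu,b)$ be a model, $k\ge2$ and $a>0$. For each $N$, fix a Borel partition of $Y$ into at most $Ce^{abN}$ sets of diameter at most $e^{-aN}$. Let $\mathcal Q_N$ be its join with its preimage under $T^N$, so that $\#\mathcal Q_N\le Ce^{2abN}$. We define a probability measure on $Y^k$ by
\[
\nu_N^a=\sum_{U\in\mathcal Q_N,\ \nu(U)>0}\nu(U)\,\nu_U^{\otimes k},
\]
where $\nu_U$ is the normalized restriction of $\nu$ to $U$. All marginals of $\nu^a_N$ equal $\nu$. For $\nu_N^a$-a.e.\ $(y^1,\dots,y^k)$, the points $y^i$ are within $e^{-aN}$ of each other, and so are the points $T^Ny^i$. If $H\subset Y$ is measurable, Jensen's inequality and the ergodic theorem give
\begin{equation}\label{Jensen}
\limsup_{N\to\infty}\nu_N^a\{y^i,T^Ny^i\in H\text{ for all }i\}\ge\limsup_{N\to\infty}\nu(H\cap T^{-N}H)^k\ge\nu(H)^{2k}.
\end{equation}

\begin{definition}
Consider $k$ orbit segments $(x^i_n)_{0\le n\le N}$ in $M$. A time $j\in\{1,\dots,N-1\}$ is a \emph{marker} for the $i$-th segment if
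\[
|x^i_j-x^{i'}_n|\ge r_N\qquad\text{for all }(i',n)\ne(i,j).
\]
The segments are \emph{marked} if each of them has a marker.
\end{definition}

\begin{lemma}\label{lem:markers}
Let $\phi\colon Y\to M$ be measurable, with $\phi\circ T=g\circ\phi$ and $\mu=\phi_*\nu$. If $2ab<h_\mu(g)$, then the segments $x^i_n=\phi(T^ny^i)$ are marked with $\nu^a_N$-probability tending to $1$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to find a marker for the first segment. Choose $h_0$ with $2ab<h_0<h_\mu(g)$, and let $\delta$ be given by Theorem~\ref{thm:entropy}$(i)$. Let $J$ be the set of multiples of $\ell$ in $[1,N-1]$. Then $\#J\le C\sqrt N$, and every integer in $[0,N]$ is within $\ell$ of $J$.

By Lemma~\ref{lem:recurrence} there are positive numbers $\eps_N\to0$ with $\mu(S_N)\le\eps_N^2$. Let $G_N$ be the set of points $x$ such that
\[
\mu(B_N^g(x,\delta))\le e^{-h_0N}\qquad\text{and}\qquad\#\{j\in J:g^jx\in S_N\}\le\eps_N\#J.
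\]
By the choice of $\delta$ and Markov's inequality, $\mu(G_N)\to1$.

Fix the segments with indices $2,\dots,k$. Let $X\subset G_N$ be the set of starting points $x$ for which the first segment has no marker. For $x\in X$ and $j\in J$, either $g^jx\in S_N$, or $g^jx$ is within $r_N$ of a point of one of the fixed segments. In the first case we record a point within $r_N$ of $g^jx$, taken from a fixed $r_N$-dense set of cardinality at most $Cr_N^{-d}$. Otherwise we record the point of the fixed segment. The number of possible records is at most
\[
2^{\#J}\,\big(k(N+1)\big)^{\#J}\,\big(Cr_N^{-d}\big)^{\eps_N\#J}=e^{o(N)}.
\]
Two points with the same record have $d^g_N$-distance at most $2L^\ell r_N$, which is less than $\delta$ for large $N$. As $X\subset G_N$, it follows that $\mu(X)\le e^{-h_0N+o(N)}$, uniformly in the fixed segments.

Now integrate over $y^1$ first and use $\nu(U)\nu_U\le\nu$. The probability that $\phi(y^1)\in G_N$ and that the first segment has no marker is at most $\#\mathcal Q_N\,e^{-h_0N+o(N)}$, which tends to $0$.
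\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
We use the model $(M,f,\mu,d)$ with $k=2D+\dim W+1$, and fix $a>0$ with $2ad<h_\mu(f)$. For $\mathbf x=(x^1,\dots,x^k)$ put $x^i_n=f^nx^i$ and $\eta^i_n=\eta_n(x^i)\in\R^D$, as in Lemma~\ref{lem:finite}. Consider the functional
\[
F_{N,\mathbf x}(w)=\sum_{i=1}^kc_i\sum_{n=1}^N\langle\eta^i_n,w(x^i_n)\rangle,
\]
where the real coefficients $c_i$ are chosen so that
\begin{equation}\label{relations}
\max_i|c_i|=1,\qquad\sum_ic_i\eta^i_0=\sum_ic_i\eta^i_N=0,\qquad F_{N,\mathbf x}|_W=0.
\end{equation}
Apart from the normalization, these are $k-1$ homogeneous linear equations. Hence a solution exists, and Gaussian elimination provides one that is measurable in $\mathbf x$.

We first show that $F_{N,\mathbf x}$ is rarely small on the random section $w_\omega(x)=\pi_x\xi_\omega(x)$. For $\beta>0$, let $\mathcal G_{N,\beta}$ be the set of $\mathbf x$ whose segments are marked and satisfy~\eqref{neutral} with $\kappa=\beta/2$. Since $\chi=0$, Lemmas~\ref{lem:finite} and~\ref{lem:markers} give $\nu^a_N(\mathcal G_{N,\beta})\to1$. Given $\mathbf x\in\mathcal G_{N,\beta}$, choose $i$ with $|c_i|=1$, a marker $j$ for the $i$-th segment, and $z\in Z_N$ within $\rho_N$ of $x^i_j$. By~\eqref{bump}, $F_{N,\mathbf x}(w_\omega)$ is an affine function of $\omega_{N,z}$ with gradient $t_Nc_i\eta^i_j$. Therefore
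\[
\PP\big\{|F_{N,\mathbf x}(w_\omega)|\le e^{-\beta N}\big\}\le Ct_N^{-1}e^{-\beta N/2}.
\]
These bounds are summable in $N$. By Fubini's theorem, we can fix $\omega$ such that, for every rational $\beta>0$,
\begin{equation}\label{rare}
\nu^a_N\big\{\mathbf x\in\mathcal G_{N,\beta}:|F_{N,\mathbf x}(w_\omega)|\le e^{-\beta N}\big\}\to0.
\end{equation}

Suppose that some input in $w_\omega+W$ has an output $v$ that is $\alpha$-H\"older on a set $H$ of positive measure. By~\eqref{pairing} and~\eqref{relations}, for almost every $\mathbf x$,
\[
F_{N,\mathbf x}(w_\omega)=\sum_ic_i\Big(\langle\eta^i_N,v(x^i_N)-v(x^1_N)\rangle-\langle\eta^i_0,v(x^i_0)-v(x^1_0)\rangle\Big).
\]
Take a rational $\beta\in(0,a\alpha/2)$. If $\mathbf x\in\mathcal G_{N,\beta}$ and all $2k$ endpoints lie in $H$, the right-hand side has absolute value at most $Ce^{\beta N/2-a\alpha N}$. This is at most $e^{-\beta N}$ for large $N$. In view of~\eqref{Jensen}, we have a contradiction with~\eqref{rare}.
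\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CF}]
If $h_{\rm top}(f)>0$, there is an ergodic measure of positive entropy. Apply Theorem~\ref{thm:converse} to the cocycle $A\equiv1$ on $M\times\R$, with $W$ a complement of the given subspace. Every coset $w+W$ contains an input $u\circ f-u$, which has the H\"older output $u\circ f$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:entropy}
The functionals $F_{N,\mathbf x}$ are approximate, finite-time relatives of the periodic cycle functionals of Katok and Kononenko~\cite{KK}. Entropy is essential for their construction. Indeed, the cocycle $A\equiv-1$ over a Diophantine rotation of the circle has zero exponent, but Fourier series provide a smooth output for every smooth input.
\end{remark}

\begin{remark}\label{rem:bounded}
In Theorem~\ref{thm:Mather}$(iii)$, bounded outputs do not suffice, even for $A=Df$. We show this by a block construction in the spirit of~\cite{HK}.

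Let $N_m=3^{m+m_0}$, and let $\mathcal B_0$ consist of all binary words of length $N_0$. For $m\ge1$, classify the concatenations of three words of $\mathcal B_{m-1}$ by their first $m$ letters, their last $m$ letters, and the signed number of occurrences of each word of length $m$. Here an occurrence at position $n$ counts $(-1)^n$. Let $\mathcal B_m$ be a largest class. There are at most $4^m(2N_m+1)^{2^m}$ classes, so for large $m_0$ we have $N_m^{-1}\log\#\mathcal B_m\ge\frac12\log2$ for all $m$. The subshifts formed by concatenating words of $\mathcal B_m$ decrease with $m$. Their intersection $\Sigma$ has entropy at least $\frac12\log2$ and hence carries an ergodic measure $\mu$ of positive entropy.

Let $\varphi$ depend on $m$ consecutive coordinates. Since $N_m$ is odd, the contributions of two consecutive $\mathcal B_m$-blocks to an alternating Birkhoff sum of $\varphi$ cancel. These sums are therefore bounded on $\Sigma$ by $3N_m\|\varphi\|_\infty$. Realize the full shift as an affine horseshoe, with rates $10^{\pm1}$, of a surface diffeomorphism $g$. On the horseshoe, a Lipschitz function $w$ is a sum of functions $\varphi_m$ that depend on $2m+1$ coordinates and satisfy $\|\varphi_m\|_\infty\le C10^{-m}$. As $\sum_m10^{-m}N_{2m+1}<\infty$, the sums $v_N=\sum_{0\le n<N}(-1)^nw\circ g^{-n}$ are uniformly bounded on $\Sigma$. Any weak-$*$ limit point $v\in L^\infty(\mu)$ of their Ces\`aro means solves $v+v\circ g^{-1}=w$.

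Finally, let $f(x,\vartheta)=(gx,-\vartheta)$ with $\vartheta\in\R/\mathbb Z$. The measure $\mu\times\delta_0$ has positive entropy and a zero exponent. Yet every smooth vector field has a bounded measurable output: use the above along the circle, and uniform hyperbolicity along the surface.
\end{remark}

\section{From structural stability to nonuniform hyperbolicity}\label{sec:stability}
We cannot derive Theorem~\ref{thm:stability} from Theorem~\ref{thm:converse} by differentiation, because nothing is assumed about how the conjugacy depends on the perturbation. Instead, we estimate directly the probability that a perturbed map has the orbits which a H\"older conjugacy would produce.

In this section $\cE=TM$. Let $p$ be the nearest point retraction onto $M$. We restrict it to a compact tubular neighbourhood on which $\|Dp(q)-\pi_{p(q)}\|\le\frac12$. Given a nonempty open set $\mathcal U\subset\Diff^\infty(M)$, fix $f_0\in\mathcal U$ and $s>0$ so small that all maps
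\[
g_\omega(x)=p\big(f_0(x)+s\,\xi_\omega(x)\big),\qquad\omega\in\Omega,
\]
are defined and belong to $\mathcal U$. They form a compact subset of $\Diff^\infty(M)$. The measure in Theorem~\ref{thm:KS} will be the distribution of $g_\omega$.

Set $k=6d$. Let $\beta,\eps,\delta>0$, and let $\mathbf c=(c^i_n)_{1\le i\le k,\,0\le n\le N}$ be an array of points of $M$. A \emph{configuration} for $\omega$ consists of $k$ orbit segments $(x^i_n)_{0\le n\le N}$ of $g_\omega$ such that:
\begin{enumerate}
\item[(C1)] $|x^i_n-c^i_n|\le\delta$ for all $i$ and $n$;
\item[(C2)] $|x^i_0-x^1_0|\le e^{-2\beta N}$ and $|x^i_N-x^1_N|\le e^{-2\beta N}$ for all $i$;
\item[(C3)] along each segment, $Dg_\omega$ satisfies~\eqref{apriori} and has an adjoint solution satisfying~\eqref{neutral} with $\kappa=\beta/20$;
\item[(C4)] the segments are marked.
\end{enumerate}
Let $E_N(\mathbf c)$ be the set of $\omega$ for which a configuration exists. All four conditions are closed, so the set $\{(\omega,\mathbf c):\omega\in E_N(\mathbf c)\}$ is compact.

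\begin{proposition}\label{prop:rare}
For every $\beta>0$ there are $\eps,\delta>0$ and $N_0$ such that $\PP(E_N(\mathbf c))\le e^{-\beta N/4}$ for all $N\ge N_0$ and all arrays $\mathbf c$.
\end{proposition}

The general plan, namely to discretize the possible trajectories and to estimate the parameters compatible with each of them, follows Kaloshin and Hunt~\cite{KaH}.

\begin{proof}
Let $L\ge\max\{2,e^\beta\}$ be a Lipschitz constant for all $g_\omega$, and put
\[
m_*=\frac{4\log L}{\beta}\ge4,\qquad\gamma=\frac\beta{50},\qquad\eps=\frac{\beta}{50\,d\,m_*}.
\]
Let $\delta$ be given by Theorem~\ref{thm:Yomdin} for $\gamma$ and the family $\{g_\omega\}$. We abbreviate
\[
\tau=e^{-\beta N},\qquad K=e^{\eps N}\le\tau^{-1/200},\qquad\sigma=K^{-2}.
\]
All estimates below hold for large $N$, uniformly in $\mathbf c$.

Divide $[-1,1]^D$ into equal closed cubes with side in $[\tau/2,\tau]$. We condition on all $\omega_{N',z}$ with $N'\ne N$ and, for each $z\in Z_N$, on the cube containing $\omega_{N,z}$. This confines $\omega$ to a box $\Lambda$, on which the $\omega_{N,z}$ are independent and uniform in their cubes. It suffices to bound the conditional probability uniformly in $\Lambda$. Note that $\|g_\omega-g_{\omega'}\|_{C^0}\le C\tau$ for $\omega,\omega'\in\Lambda$.

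\medskip
\emph{Step 1: sorting configurations into types.} Fix a map $\bar g$ with parameter in $\Lambda$. Divide $[0,N]$ into at most $m_*$ consecutive intervals with integer endpoints and length at most $m=\lfloor\beta N/(2\log L)\rfloor$. For $\omega\in\Lambda$, the orbits of a point under $g_\omega$ and $\bar g$ stay within $C\tau L^m\le C\tau^{1/2}$ of each other for $m$ steps. This is less than $\min\{\delta/2,\sigma/4\}$.

Fix $i$ and one of the intervals, say $[n,n+l]$. By (C1), the point $x^i_n$ of any configuration with parameter in $\Lambda$ belongs to
\[
\big\{x:|\bar g^jx-c^i_{n+j}|\le\tfrac32\delta\text{ for }0\le j\le l\big\}.
\]
This set lies in a $d^{\bar g}_l$-ball of radius $3\delta$. It is therefore covered by at most $Ce^{\gamma l}\sigma^{-d}$ closed sets of $d^{\bar g}_l$-diameter at most $\sigma/2$. A \emph{class} for the $i$-th segment specifies, for each interval, one of these sets containing its initial point. The number of classes is at most
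\[
Ce^{\gamma N}\sigma^{-dm_*}=C\tau^{-3/50}\le\tau^{-1/8}.
\]
Two segments in the same class are within $\sigma$ of each other at all times, even if they belong to different parameters in $\Lambda$.

Fix also a cover of $M$ by at most $C\tau^{-2d}$ closed balls of radius $\tau^2$. A \emph{type} specifies a class and a marker $j_i$ for each segment, together with balls of this cover containing $x^1_0$ and $x^1_N$. Every configuration has a type, and the number of types is at most
\begin{equation}\label{types}
CN^k\,\tau^{-k/8-4d}.
\end{equation}
The parameters in $\Lambda$ that admit a configuration of a given type form a compact set. We claim that its conditional probability is at most $\tau^{7k/8}$.

\medskip
\emph{Step 2: separating the parameters.} Fix a type that occurs. Take one configuration of this type, and choose $z_i\in Z_N$ within $\rho_N$ of its point $x^i_{j_i}$. Since $\sigma\le\rho_N$, property~\eqref{bump} applies to every configuration of this type: the function $\theta_{N,z_i}$ equals $1$ at $x^i_{j_i}$ and vanishes at all other points of the configuration. In particular, the $z_i$ are distinct.

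We now fix all coordinates except $\omega_i:=\omega_{N,z_i}$, $1\le i\le k$. We may assume that some remaining parameter $\omega$ admits a configuration $(x^i_n)$ of the given type, and we fix it as a reference. Let $\tilde\omega$ be any other such parameter, with configuration $(\tilde x^i_n)$. We will show that each $\tilde\omega_i$ lies in a thin slab determined by the reference.

\medskip
\emph{Step 3: comparing two configurations.} Fix $i$ and omit it from the notation for points. Write $j=j_i$ and
\[
\Delta=\max_{0\le n\le N}|\tilde x_n-x_n|\le\sigma,\qquad u_n=\pi_{x_n}(\tilde x_n-x_n).
\]
Then $u_n=\tilde x_n-x_n+O(\Delta^2)$. By (C2) and the definition of a type, $|u_0|+|u_N|\le C\tau^2$.

By Step 2, $g_{\tilde\omega}(\tilde x_n)=g_\omega(\tilde x_n)$ for $n\ne j$. With $q=f_0(x_j)+s\xi_\omega(x_j)$, Taylor's formula gives
\[
g_{\tilde\omega}(\tilde x_j)-g_\omega(\tilde x_j)=st_N\,Dp(q)(\tilde\omega_i-\omega_i)+O(\tau^2+\tau\Delta).
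\]
Moreover, $g_\omega(\tilde x_n)-g_\omega(x_n)=Dg_\omega(x_n)u_n+O(\Delta^2)$ for all $n$. Hence the defects of $(u_n)$ along the reference segment are
\begin{equation}\label{defects}
e_{n+1}=\mathbf 1_{\{n=j\}}\,st_N\,Dp(q)(\tilde\omega_i-\omega_i)+O(\Delta^2+\tau^2),\qquad0\le n<N.
\end{equation}
Inserting this in~\eqref{apriori} yields $\Delta\le CK(\tau+N\Delta^2)$. Since $CKN\Delta\le CN/K\le\frac12$, we conclude that $\Delta\le CK\tau$.

Let $(\eta_n)$ be the adjoint solution along the reference segment given by (C3), so that $\tau^{0.05}\le|\eta_n|\le\tau^{-0.05}$. Put $\zeta=Dp(q)^*\eta_{j+1}$. Since $p(q)=x_{j+1}$, we have $|\zeta|\ge\frac12|\eta_{j+1}|\ge\frac12\tau^{0.05}$. From~\eqref{pairing} and~\eqref{defects},
\[
st_N\,|\langle\zeta,\tilde\omega_i-\omega_i\rangle|\le CN\tau^{-0.05}K^2\tau^2\le CN\tau^{1.94}.
\]
The vector $\zeta$ depends only on the reference. Thus $\tilde\omega_i$ lies in a fixed slab of width at most $CNt_N^{-1}\tau^{1.89}$. The relative volume of this slab in a cube of side at least $\tau/2$ is at most $CNt_N^{-1}\tau^{0.89}\le\tau^{7/8}$. This holds for each of the $k$ independent coordinates, so Fubini's theorem proves the claim made in Step 1.

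Multiplying by~\eqref{types} and recalling that $k=6d$, we bound the conditional probability of $E_N(\mathbf c)$ by
\[
CN^k\tau^{3k/4-4d}=CN^k\tau^{d/2}\le\tau^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Fix a model and a countable dense set $\mathcal H\subset C(Y,M)$. For $\psi\in\mathcal H$ and $\mathbf y\in Y^k$, let $\mathbf c(\psi,\mathbf y)$ be the array $(\psi(T^ny^i))$. For each $\beta$ we use the values of $\eps$ and $\delta$ from Proposition~\ref{prop:rare}. The bounds in that proposition are summable in $N$. By Fubini's theorem, for $\PP$-a.e.\ $\omega$,
\begin{equation}\label{rare2}
\nu^a_N\big\{\mathbf y:\omega\in E_N(\mathbf c(\psi,\mathbf y))\big\}\to0
\end{equation}
for all $\psi\in\mathcal H$ and all rational $a,\beta>0$.

Fix such an $\omega$ and put $g=g_\omega$. Let $\phi$ be as in the theorem, $\alpha$-H\"older on a set $H$ with $\nu(H)>0$. The measure $\mu=\phi_*\nu$ is ergodic. Suppose that $\chi(g,\mu)<\alpha h_\mu(g)/(80b)$. Then there are rational $a,\beta>0$ with
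\[
2ab<h_\mu(g)\qquad\text{and}\qquad20\,\chi(g,\mu)<\beta<\frac{a\alpha}2.
\]
Choose $\psi\in\mathcal H$ within $\delta$ of $\phi$, and consider the orbit segments $x^i_n=\phi(T^ny^i)$.

They always satisfy (C1) for the array $\mathbf c(\psi,\mathbf y)$. By Lemmas~\ref{lem:finite} and~\ref{lem:markers}, they satisfy (C3) and (C4) with $\nu^a_N$-probability tending to $1$. If all $y^i$ and $T^Ny^i$ lie in $H$, the distances in (C2) are at most $Ce^{-a\alpha N}$, so (C2) holds for large $N$. By~\eqref{Jensen}, the upper limit of the probabilities in~\eqref{rare2} is at least $\nu(H)^{2k}>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Since $\Diff^\infty(M)$ is dense in $\Diff^r(M)$, there is a nonempty open set $\mathcal U\subset\Diff^\infty(M)$ all of whose elements are bi-H\"older conjugate to $f$. Construct the family $g_\omega$ in $\mathcal U$. Let $\Omega_n$ be the set of $\omega$ for which some conjugacy is $\frac1n$-H\"older together with its inverse. These sets cover $\Omega$, so one of them has positive outer measure. Fix it and put $\alpha=1/n$.

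Let $\mu$ be ergodic for $f$ with $h_\mu(f)>0$. The set of full measure that Theorem~\ref{thm:KS} provides for the model $(M,f,\mu,d)$ meets $\Omega_n$. Hence there are $g$ and a homeomorphism $\phi$ with $\phi\circ f=g\circ\phi$, such that $\phi^{\pm1}$ are $\alpha$-H\"older and
\[
\chi(g,\phi_*\mu)\ge\lambda_0:=\frac{\alpha}{80d}\,h_\mu(f)>0.
\]
Let $d_s$ and $d_u$ be the numbers of negative and positive exponents of $\phi_*\mu$. Then $d_s+d_u=d$.

Take $\lambda\in(0,\lambda_0)$ such that $\pm\alpha\lambda$ are not exponents of $\mu$. Since $\phi^{-1}$ is $\alpha$-H\"older,
\[
\phi^{-1}\big(W^\lambda_g(\phi(x))\big)\subset W^{\alpha\lambda}_f(x).
\]
An injectively immersed Euclidean space is a countable union of compact embedded balls. By the countable sum theorem~\cite{HW}, its topological dimension as a subspace of $M$ equals its dimension as a manifold. Topological dimension is monotone and invariant under homeomorphisms. Theorem~\ref{thm:stable}, applied at a typical point, now shows that $\mu$ has at least $d_s$ exponents smaller than $-\alpha\lambda$.

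The same argument for $f^{-1}$ and $g^{-1}$ gives at least $d_u$ exponents larger than $\alpha\lambda$. This accounts for all exponents of $\mu$. Letting $\lambda\to\lambda_0$ proves the theorem with $c=\alpha^2/(80d)$.
\end{proof}

\begin{remark}
The exceptional set in Theorem~\ref{thm:KS} has to depend on the model. Bochi, Bonatti and D\'iaz~\cite{BBD} exhibit open sets of diffeomorphisms $g$ that have an ergodic measure of positive entropy with a zero exponent, and each such $g$ is a model for itself. Theorem~\ref{thm:KS} shows that no single one of these measures has a H\"older continuation to all nearby maps that keeps both positive entropy and a zero exponent.
\end{remark}

\end{document}
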